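\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage,enumerate,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bq}{\bm{q}}
\newcommand{\bh}{\bm{h}}
\newcommand{\bF}{\bm{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vnorm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\huge Line Spectral Estimation at the Cram\'er--Rao Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
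Consider $n$ noisy equispaced samples of a mixture of sinusoids. We prove that
the Cram\'er--Rao bound for the frequencies is attained in polynomial time,
constant included, as soon as its own error bars, widened by a factor of order
$\sqrt{\log n}$, are disjoint and shorter than $1/n$. The bound in question is
that of $(1-\eps)n$ samples, for any fixed $\eps>0$. Nothing else is assumed
about the signal. The number of lines is unknown and may be proportional to
$n$, the lines may cluster in any pattern, and all constants depend only on
$\eps$. The estimator is a semidefinite relaxation of Prony's equations followed
by a debiasing step. A converse, valid for every individual signal, shows that
the resolution condition is necessary up to the factor $\sqrt{\log n}$ and the
same allowance of samples. The logarithm is needed already for a single line.
\end{abstract}

\section{Introduction}

How accurately can spectral lines be located from noisy samples? For fifty
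years the working answer has been the Cram\'er--Rao bound \cite{rife,stoica}.
It attaches an error bar to every line of every signal, and a widely used rule
declares neighboring lines resolvable when the error bars are smaller than their
spacing \cite{lee,smith}. But it is only a lower bound, obtained from an
infinitesimal calculation. It does not say at what noise level it can be
reached, or whether a tractable estimator reaches it. This paper answers both
questions, uniformly over signals.

We observe $n=2m+1\ge3$ samples
\begin{equation}\label{signal}
y_t=x_t+w_t,\qquad x_t=\sum_{l=1}^k c_le^{\ii tf_l},\qquad -m\le t\le m.
\end{equation}
The number $k\ge1$, the distinct frequencies $f_l\in\R/2\pi\Z$ and the nonzero
complex amplitudes $c_l$ are unknown. The $w_t$ are independent circularly
symmetric complex Gaussians of known variance $\sigma^2$.

Fix $\eps\in(0,1/4]$ and put $M=\lfloor(1-\eps)m\rfloor$. Let $s_j^2$ be the
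Cram\'er--Rao bound for $f_j$ from the samples $|t|\le M$. That is, $s_j^2$ is
the diagonal entry for $f_j$ of the inverse Fisher information of the $3k$ real
parameters, and $s_j=\infty$ if the information is singular. We compare each
error bar with the local spacing:
\[
\Delta_j=\min\Big\{\frac1n,\ \min_{l\ne j}|f_l-f_j|\Big\},\qquad
\rho=\max_j\frac{s_j}{\Delta_j},
\]
where distances are measured on the circle. Our first theorem says that all
the lines are resolved once $\rho$ is small.

\begin{theorem}\label{resolve}
There are constants $c,C>0$ depending only on $\eps$, and an estimator computed
from $y$ and $\sigma$ by semidefinite programming, with the following property.
For every signal \eqref{signal} such that
\begin{equation}\label{cond}
\rho\le\frac{c}{\sqrt{\log n}},
\end{equation}
with probability at least $1-1/n$ the estimator returns exactly $k$
frequencies, which can be labeled $\phi_1,\dots,\phi_k$ so that
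\[
|\phi_j-f_j|\le Cs_j\sqrt{\log n}\qquad\text{for all }j.
\]
\end{theorem}

The second theorem is our main result. Under the same condition, both the
logarithm and the constant can be removed from the error of each line.

\begin{theorem}\label{efficient}
There are a constant $c>0$ depending only on $\eps$, and a randomized
polynomial-time estimator computed from $y$, $\sigma$ and $\eps$, with the
following property. For every signal satisfying \eqref{cond}, the returned
frequencies can be labeled so that
\[
\PP\big(|\hat f_j-f_j|>t\,s_j\big)\le\PP(|Z|>t)+\eps+\frac1n
\qquad\text{for all $j$ and all $t>0$}.
\]
Here $Z$ is a standard normal variable, and the error counts as infinite if
the number of returned frequencies is not $k$.
\end{theorem}

The number of lines, their arrangement, their dynamic range and their phases
enter these statements only through $s_j$ and $\Delta_j$. In particular there
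is no condition on minimum separation, cluster size or local density.
Theorem~\ref{lower} supplies the converse: for every signal, the ratio of error
bars to spacings also bounds from below the relative error of any estimator,
biased or not.

Attaining the Cram\'er--Rao bound of each signal is more than attaining a
minimax rate. For a cluster of $k$ lines at spacing $\delta\ll1/n$, the
worst-case noise tolerance scales as $(n\delta)^{2k-1}$ \cite{bgy}. For almost
every choice of phases our estimator tolerates noise that scales as
$(n\delta)^{\lceil3k/2\rceil-1}$ (Corollary~\ref{cluster}). For separated lines
it needs only amplitudes of order $\sigma\sqrt{\log(n)/n}$, however many lines
there are, and it works down to the sharp separation threshold
(Corollary~\ref{separated}).

The price of this uniformity is the parameter $\eps$: with $n$ samples we match
the bound for $(1-\eps)n$ samples. For bounded $k$ the two bounds agree as
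$\eps\to0$ and $n\to\infty$, uniformly over signals
(Section~\ref{sec:examples}). For very large clusters they can be far apart.

The proofs rest on one observation. Let $q$ be the trigonometric polynomial
that vanishes at the true frequencies, and let $\tilde q$ be any other real one
of the same degree. The residual that $\tilde q$ leaves in Prony's equations is
\emph{exactly} a tangent vector to the model, and the residues of $\tilde q/q$
are its frequency velocities. So the Fisher information controls finite errors
as well as infinitesimal ones. The identity is linear in $\tilde q$. It
therefore also holds for vector-valued $\tilde q$, which is what a semidefinite
relaxation produces.

Section~\ref{sec:prior} reviews earlier work, and Section~\ref{sec:alg} defines
the estimator. The lower bound is in Section~\ref{sec:lower}.
Section~\ref{sec:proofs} proves the two theorems, with three estimates deferred
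to the appendices. Section~\ref{sec:examples} evaluates the results for separated
and for clustered lines.

\section{Prior Art in Frequency Estimation}\label{sec:prior}

Earlier guarantees fall into three groups.

The first is \emph{asymptotic}. For a fixed signal, least squares attains the
Cram\'er--Rao bound in the limit \cite{walker,rife}, but it requires solving a
nonconvex problem. The bound itself has been studied in detail for close
frequencies \cite{lee,smith,wen} and near the Rayleigh limit \cite{hockmann}.
Chen and Moitra \cite{chenmoitra}, writing about the analogous problem in
optics, point out that resolution criteria based on it had come without
finite-sample algorithmic guarantees.

The second group assumes \emph{separated} frequencies. Building on the dual
certificates of Cand\`es and Fernandez-Granda \cite{cfg}, Tang, Bhaskar and
Recht \cite{tbr} proved that atomic norm soft thresholding denoises at nearly
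the minimax rate. They also showed that it localizes lines of amplitude larger
than a multiple of $\sigma k\sqrt{\log(n)/n}$. They asked whether the dependence
on $k$ and the possibility of spurious lines could be removed, and that question
is our starting point. Li and Tang \cite{litang} obtained exactly $k$ lines, with
error of order $\sigma\sqrt{\log n}/(|c_j|n^{3/2})$, for a weighted program
under a noise condition involving the dynamic range. The rate $n^{-3/2}$ is also
known, up to logarithms, for ESPRIT \cite{ding} and MUSIC \cite{fll}; see
\cite{huber,huang} for recent work on subspace methods. Moitra \cite{moitra}
identified the sharp separation threshold.

The third group treats \emph{clusters} in the worst case, following Donoho
\cite{donoho}. Batenkov, Goldman and Yomdin \cite{bgy} found the minimax rates
for a cluster, with constants depending on the number of lines. Katz, Diab and
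Batenkov \cite{katz} showed that Prony's method attains them when the bandwidth
is fixed. For two lines, the dependence of resolution on the relative phase is
studied in \cite{he}.

To our knowledge, no earlier estimator, tractable or not, was known to attain
the Cram\'er--Rao bound under a condition that is uniform over configurations
and over $k$.

Several of our ingredients have precedents. Fitting a conjugate-symmetric
annihilating polynomial is the basis of the iterative method of Bresler and
Macovski \cite{iqml}. Cifuentes \cite{cifuentes} gave a semidefinite relaxation
for structured rank deficiency that lifts products of the kernel vector and the
perturbation, and proved it exact for sufficiently small noise. We read off
frequencies from conjugate pairs of zeros, as root-MUSIC does \cite{barabell}.
Our second stage combines the debiasing programs of \cite{zhang,javanmard} with
Gaussian data splitting \cite{rasines}. The lower bound moves along a line of
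annihilating polynomials, in the spirit of the Prony curves of \cite{agy}.

\section{Frequency Localization using Annihilating Polynomials}\label{sec:alg}

From now on the symbols $\lesssim$, $O(\cdot)$, $c$ and $C$ involve constants
that depend only on $\eps$, unless we say otherwise. When $u\in\C$ is a
difference of frequencies, $|u|$ is its distance from $2\pi\Z$. We write
\[
\omega(u)=1+n|u|,\qquad \sn u=2\sin(u/2),\qquad \ct u=\tfrac12\cot(u/2).
\]
Then $\omega(u+v)\le\omega(u)\omega(v)$, we have $|\sn u|\asymp|u|$ for
$|\Im u|\le1$, and
\begin{equation}\label{ctdiff}
\ct(z-f)-\ct(z'-f)=-\frac{\sn(z-z')}{\sn(z-f)\,\sn(z'-f)}.
\end{equation}

For an integer or half-integer $d\ge0$, let $\T_d$ be the span of
$e^{\ii t\xi}$, $t=-d,-d+1,\dots,d$. A nonzero element has at most $2d$ zeros
modulo $2\pi$. We call a function real if it is real on $\R$, and we put
$\vnorm P^2=\frac1{2\pi}\int_0^{2\pi}|P|^2$. A polynomial
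$P=\sum P_te^{\ii t\xi}\in\T_m$ acts on samples by $\ip yP=\sum_ty_tP_t$, so that
$\ip xP=\sum_lc_lP(f_l)$. With $\xi_a=2\pi a/n$ for $|a|\le m$ and
$\hat w(\xi)=\sum_tw_te^{-\ii t\xi}$, we have
\begin{equation}\label{quad}
\ip wP=\frac1n\sum_a\hat w(\xi_a)P(\xi_a),\qquad
\vnorm P^2=\frac1n\sum_a|P(\xi_a)|^2 .
\end{equation}

Let $L$ be the line $\Im z=1/n$. Moving from $\R$ to $L$ changes each
coefficient of $P\in\T_m$, and hence its $L^2$ norm, by a factor between
$e^{-1/2}$ and $e^{1/2}$. Therefore
\begin{equation}\label{mult}
\sup_L|P|\le\sqrt{en}\,\vnorm P,\qquad
\vnorm{GP}\le e\,\sup_L|G|\,\vnorm P\quad\text{if $G$ is meromorphic and }GP\in\T_m .
\end{equation}
The spare samples are used for localization. Put $b=\lfloor\eps m/3\rfloor$, so
that $M+3b\le m$, and let
\[
\chi(u)=\left(\frac{\sin((b+1)u/2)}{(b+1)\sin(u/2)}\right)^2\in\T_b .
\]
This Fej\'er kernel satisfies $0\le\chi\le\chi(0)=1$ on $\R$,
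$|\chi(u)|\lesssim\omega(u)^{-2}$ for $|\Im u|\le1/n$, and
$\vnorm\chi\lesssim n^{-1/2}$.

\subsection{The Cram\'er--Rao Bound and Prony's Equations}

A tangent vector to the model at $x$ is a sequence $v$ of the form
\[
\ip vP=\sum_l\big(\beta_lP(f_l)+c_lg_lP'(f_l)\big),\qquad \beta_l\in\C,\ g_l\in\R .
\]
Here $g_l$ is the velocity of $f_l$. The Fisher information is the quadratic
form $2\vnorm v_M^2/\sigma^2$, where $\vnorm v_M^2=\sum_{|t|\le M}|v_t|^2$. When
it is nonsingular, Hilbert space duality gives
\begin{equation}\label{crb}
s_j=\frac\sigma{\sqrt2}\max\{g_j:\vnorm v_M\le1\}=\frac\sigma{\sqrt2}\vnorm{p_j},
\end{equation}
where $p_j$ is the element of least norm in $\T_M$ such that
\begin{equation}\label{pj}
p_j(f_l)=0,\qquad \Re\big(c_lp_j'(f_l)\big)=\delta_{jl}\qquad\text{for all }l .
\end{equation}
In particular $k\le2M$ in this case.

The annihilating polynomial of $x$ is $q(\xi)=\prod_l\sn(\xi-f_l)\in\T_{k/2}$.
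The elements of $\T_m$ that vanish at every $f_l$ are the products $qB$ with
$B\in\T_{m-k/2}$, and Prony's equations say that $\ip x{qB}=0$. If
$\tilde q\in\T_{k/2}$ is real, then $F=\tilde q/q$ is periodic and bounded at
$\pm\ii\infty$. Hence
\begin{equation}\label{partial}
F(z)=F_0+\sum_lF_l\ct(z-f_l),\qquad F_l=\tilde q(f_l)/q'(f_l)\in\R .
\end{equation}
For $P=qB$ we obtain the identity mentioned in the introduction:
\begin{equation}\label{key}
\ip x{\tilde qB}=\ip x{PF}=\sum_lc_lF_lP'(f_l).
\end{equation}

\subsection{Algorithm: Semidefinite Prony Estimation}

Set $\tau=\sigma\sqrt{2n\log n}$. For an integer $0\le K\le2m$, we look for a
dimension $D$, a vector $\bq=(q_1,\dots,q_D)$ of real elements of $\T_{K/2}$,
and vectors $\bh_a\in\C^D$, such that
\begin{equation}\label{sdp}
\begin{gathered}
\ip y{\bq B}=\frac1n\sum_a\bh_aB(\xi_a)\quad\text{for all }B\in\T_{m-K/2},\\
|\bh_a|\le\tau|\bq(\xi_a)|\quad\text{for all }a,\qquad\qquad\vnorm{\bq}=1 .
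\end{gathered}
\end{equation}
The pairing acts coordinatewise and $|\cdot|$ is the Euclidean norm. The unknowns
are $K+1+2n$ real vectors, and each constraint is linear in their Gram matrix.
(A linear relation among vectors says that a squared norm is zero.) So
\eqref{sdp} is a semidefinite feasibility problem of size at most $3n$.

Take the smallest $K$ for which \eqref{sdp} is feasible, take any feasible
point, and form
\[
Q(z)=\sum_{\nu=1}^Dq_\nu(z)^2\in\T_K .
\]
Since $Q\ge0$ on $\R$, its zeros come in conjugate pairs, a real double zero
counting as a pair. We return the real part of each pair. This is the estimator
of Theorem~\ref{resolve}. It does not depend on $\eps$.

\subsection{Algorithm: Debiasing}

Draw an independent copy $\tilde w$ of the noise and put
\[
y'=y+\eps^{-1}\tilde w,\qquad y''=y-\eps\tilde w .
\]
The noises $w'=y'-x$ and $w''=y''-x$ are independent, with variances
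$(1+\eps^{-2})\sigma^2$ and $(1+\eps^2)\sigma^2$. Apply the first stage to $y'$,
with its own noise level, to get frequencies $\phi_l$. Each of them is then
refined separately. While we refine $\phi_j$, the others keep their first-stage
values. Put $\chi_j=\chi(\cdot-\phi_j)$ and
\[
\psi_j(\xi)=\ct(\xi-\phi_j),\qquad
\psi_l(\xi)=\omega(\phi_l-\phi_j)\frac{\sn(\xi-\phi_j)}{\sn(\xi-\phi_l)}\quad(l\ne j).
\]
With a small constant $\lambda=\lambda(\eps)$, consider the second-order cone
program
\begin{equation}\label{debias}
\begin{aligned}
\underset{P\in\T_{M+b}}{\text{minimize}}\quad&
\sigma\vnorm P+\lambda\max_{l\ne j}\big|\Re\ip{y'}{\chi_j^2P\psi_l}\big|\\
\text{subject to}\quad&P(\phi_l)=0\ \text{ for all }l,\qquad
\Re\ip{y'}{\chi_j^2P\psi_j}=1 .
\end{aligned}
\end{equation}
An empty maximum is zero. Solve \eqref{debias}, replace $\phi_j$ by
$\phi_j+\Re\ip{y'}{\chi_j^2P}$, and do this $\lceil\log_2n\rceil$ times. Then
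solve it once more and return
\[
\hat f_j=\phi_j+\Re\ip{y''}{\chi_j^2P}.
\]
If a program is infeasible, return the current $\phi_j$. This is the estimator
of Theorem~\ref{efficient}.

\begin{remark}
The procedure solves $O(n\log n)$ convex programs, each with $O(n^2)$ variables,
and finds the zeros of one polynomial. This is the sense in which it takes
polynomial time. As is customary, we treat these operations as exact.
\end{remark}

\section{What is the best resolution we can hope for?}\label{sec:lower}

Let $\rho^\circ$ be defined like $\rho$, but with the Cram\'er--Rao bounds for
all $n$ samples, and suppose that it is finite. Given a small $u>0$, we
construct a signal close to $x$ in which some frequency has moved by the
fraction $u$ of its spacing.

Let $j$ attain the maximum defining $\rho^\circ$. By \eqref{crb} with $m$ in
place of $M$, there is a tangent vector $v^\circ$ with
\[
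\vnorm{v^\circ}_m=\frac{\sigma}{\sqrt2\rho^\circ},\qquad g^\circ_j=\Delta_j,\qquad
|g^\circ_l|\le\Delta_l\ \text{ for all }l.
\]
Define $v$ by $\ip vP=\ip{v^\circ}{\chi(\cdot-f_j)P}$. It is a tangent vector
with velocities $g_l=\chi(f_l-f_j)g_l^\circ$, and
$\vnorm v_M\le\vnorm{v^\circ}_m$. Put $g(z)=\sum_lg_l\ct(z-f_l)$.

The open arcs of length $\Delta_l$ centered at the $f_l$ are disjoint. Comparison
with integrals therefore gives $\sum_l\Delta_l\,\omega(f_l-f_j)^{-2}\lesssim1/n$
and $\sum_{l\ne j}\Delta_l|f_l-f_j|^{-2}\lesssim1/\Delta_j$. The first bound
shows that $\sup_L|g|\lesssim1$. The second, with \eqref{ctdiff}, shows that
\[
g(f_j+u\Delta_j)-g(f_j-u\Delta_j)=2/u+O(u).
\]
Among the $2k$ points $f_l\pm u\Delta_l$, choose one where $|g|$ is largest, and
let $\theta$ be the reciprocal of the value of $g$ there. For small $u$ we have
$|\theta|\le2u$ and $|\theta g|\le1/2$ on $L$.

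For $0\le t<1$, the real polynomial $q(1-t\theta g)\in\T_{k/2}$ has the same sign
as $q$ at these $2k$ points. So it has a zero in each interval
$[f_l-u\Delta_l,f_l+u\Delta_l]$. Letting $t\to1$, we see that
$\tilde q=q(1-\theta g)$ has a zero $\tilde f_l$ in each interval. These $k$
zeros are all that it has, and one of them is an endpoint by the choice of
$\theta$. Thus $\max_l|\tilde f_l-f_l|/\Delta_l=u$.

The distance in $\vnorm\cdot_M$ from $x$ to the span of the sinusoids with
frequencies $\tilde f_l$ is the supremum of $|\ip x{\tilde qB}|$ over
$\tilde qB\in\T_M$ of norm at most one. For such a $B$, the polynomial $P=qB$ has
$\vnorm P\le2e$ by \eqref{mult}. By \eqref{key},
\[
|\ip x{\tilde qB}|=|\theta|\,|\ip vP|\lesssim u\sigma/\rho^\circ .
\]
Take $u=c\min\{\rho^\circ,1\}$, so that the distance is at most $\sigma/2$, and
perturb the amplitudes if necessary to make them nonzero. Two of our Gaussian
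distributions whose means are within $\sigma$ are at total variation distance
less than $3/5$. We have proved the following.

\begin{theorem}\label{lower}
There is a constant $c\in(0,1/4)$ depending only on $\eps$ with the following
property. Let $x$ be any signal with $\rho^\circ<\infty$, and put
$u=c\min\{\rho^\circ,1\}$. There is a signal $\tilde x$ with $k$ real
frequencies $\tilde f_l$ such that
\[
\vnorm{x-\tilde x}_M\le\sigma,\qquad\max_l|\tilde f_l-f_l|/\Delta_l=u .
\]
Consequently, for any estimator that uses the samples $|t|\le M$, under one of
these two signals the probability of returning $k$ frequencies with errors
smaller than $u\Delta_l/2$ for every $l$ is at most $4/5$.
\end{theorem}

Theorems~\ref{resolve} and~\ref{lower} determine the resolution threshold of
each signal, up to a factor of order $\sqrt{\log n}$ in the noise level and a
factor $1+O(\eps)$ in the sample size. The logarithm in \eqref{cond} cannot be
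dropped. The $n$ single tones $c_1e^{\ii t\xi_a}$ with
$n|c_1|^2=\sigma^2(\log n)/16$ have $\rho\asymp1/\sqrt{\log n}$ and pairwise
Kullback--Leibler divergence $(\log n)/8$. By Fano's inequality they cannot be
reliably told apart when $n$ is large.

\section{Proofs of Main Theorems}\label{sec:proofs}

\subsection{Preliminaries}

To obtain constants that do not depend on $k$, we must add up the influence of
arbitrarily many nearby lines. The spare samples make this possible, because
they reduce the error bar of a line by a factor proportional to the number of
its neighbors. Put
\[
r_l=\#\{l':|f_{l'}-f_l|\le1/n\}\ge1,\qquad u_l=s_l/r_l\le\rho\Delta_l .
\]
Partition the circle into equal arcs $I$ of length between $1/(2n)$ and $1/n$,
and write $\omega(z-I)=\inf_{\xi\in I}\omega(z-\xi)$. The following lemma is
proved in Appendix~\ref{apx:local}.

\begin{lemma}\label{local}
For every $l$ we have $\sigma\vnorm{p_l\,\chi(\cdot-f_l)}\lesssim u_l$. For every
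arc $I$ and every $z$ with $|\Im z|\le1/n$,
\begin{equation}\label{arcsum}
\sum_{\substack{l:\ f_l\in I\\|z-f_l|\ge\Delta_l/2}}\frac{u_l}{|z-f_l|}
\lesssim\frac\rho{\omega(z-I)} .
\end{equation}
\end{lemma}

\subsection{Proof of Theorem~\ref{resolve}}

Each $|\hat w(\xi_a)|^2/(n\sigma^2)$ is a standard exponential variable. So with
probability at least $1-1/n$,
\begin{equation}\label{event}
\max_a|\hat w(\xi_a)|\le\tau .
\end{equation}
The rest of the proof is deterministic and uses no other property of $w$.

By \eqref{quad}, the choice $D=1$, $\bq=q/\vnorm q$,
$\bh_a=\hat w(\xi_a)\bq(\xi_a)$ satisfies \eqref{sdp} with $K=k$. Now let
$(\bq,\bh)$ be \emph{any} feasible point with $K=k$. Put $\bF=\bq/q$, and let
$\bF_l\in\R^D$ be its residues as in \eqref{partial}. We first bound each
residue by the local size of $\bF$, which we measure by
\[
N(\theta)^2=n\int_0^{2\pi}|\bF(\xi+\ii/n)|^2\,\omega(\xi-\theta)^{-4}\,d\xi .
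\]

\begin{lemma}\label{residue}
For every $l$ we have $|\bF_l|\lesssim u_l\sqrt{\log n}\;N(f_l)$.
\end{lemma}

\begin{proof}
Write $X=\chi(\cdot-f_l)$ and $P=p_lX^3=qB\in\T_m$. Since $X$ is real and
$X(f_l)=1$, the polynomial $P$ satisfies the same conditions \eqref{pj} as $p_l$.
The residues are real, so \eqref{key} gives $\bF_l=\Re\ip x{\bq B}$. By
\eqref{sdp} and \eqref{quad},
\[
\ip x{\bq B}=\frac1n\sum_a\big(\bh_a-\hat w(\xi_a)\bq(\xi_a)\big)B(\xi_a).
\]
Now $\bq B=X\cdot p_lX^2\bF$, and the coordinates of $p_lX^2\bF$ lie in $\T_m$.
The Cauchy--Schwarz inequality and \eqref{quad} give
\[
|\bF_l|\le\frac{2\tau}n\sum_a|(\bq B)(\xi_a)|\le2\tau\vnorm X\,\vnorm{p_lX^2\bF}.
\]
Here $\tau\vnorm X\lesssim\sigma\sqrt{\log n}$. We evaluate the last norm on $L$,
at the cost of a factor $e^{1/2}$. On that line
$\sigma|p_lX|\lesssim\sqrt n\,u_l$ by \eqref{mult} and Lemma~\ref{local}, and
$|X|\lesssim\omega(\cdot-f_l)^{-2}$. The claim follows.
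\end{proof}

By \eqref{partial}, $\bF$ is a constant plus a sum of poles, and
Lemma~\ref{residue} says that the poles are weak compared with $\bF$ itself.
This forces $\bF$ to be locally almost constant away from the poles. We prove
the precise statement in Appendix~\ref{apx:flat}.

\begin{lemma}\label{flat}
Let $z_j=f_j+\ii/n$. If $\rho\sqrt{\log n}$ is small enough, then
$\bF(z_j)\ne0$, and for $0<|z-f_j|\le\Delta_j/2$,
\[
|\bF(z)-\bF(z_j)|\lesssim\sqrt{\log n}\,\Big(\rho+\frac{u_j}{|z-f_j|}\Big)|\bF(z_j)| .
\]
\end{lemma}

Put $R_j=Cu_j\sqrt{\log n}$. Choose $C$ large, and then the constant in
\eqref{cond} small, so that $R_j\le\Delta_j/4$ and
$|\bF(z)-\bF(z_j)|\le|\bF(z_j)|/20$ on the circle $|z-f_j|=R_j$. The vector
$\bm e=\bF(f_j+R_j)$ is real and nonzero, and $|\bF(z)-\bm e|\le|\bm e|/9$ on the
circle. Since $Q/q^2$ is the sum of the squares of the coordinates of $\bF$,
\[
\big|Q(z)/q(z)^2-|\bm e|^2\big|\le\big(\tfrac29+\tfrac1{81}\big)|\bm e|^2<|\bm e|^2
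\]
there. By Rouch\'e's theorem, $Q$ has exactly two zeros in the disc
$|z-f_j|<R_j$. The $k$ discs are disjoint and $Q\in\T_k$, so $Q$ has no other
zeros. The two zeros in the $j$th disc form a conjugate pair, whose real part
$\phi_j$ satisfies
\begin{equation}\label{first}
|\phi_j-f_j|\le Cu_j\sqrt{\log n}\le Cs_j\sqrt{\log n}.
\end{equation}

It remains to show that \eqref{sdp} is infeasible for $K<k$. Suppose it were
feasible, and pick a real $\theta$ outside all the discs. Multiply $\bq(\xi)$ by
$\sn(\xi-\theta)^{k-K}$ and $\bh_a$ by $\sn(\xi_a-\theta)^{k-K}$, and normalize.
This gives a feasible point with $K=k$ and $Q(\theta)=0$, a contradiction.
\qed

\subsection{Proof of Theorem~\ref{efficient}}

We use two small constants $\eta\le\lambda\le1$, to be fixed at the end. The
implied constants below do not depend on them.

Write $d_l=f_l-\phi_l$. We apply \eqref{first} to $y'$, whose noise level is a
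constant multiple of $\sigma$. If the constant in \eqref{cond} is small enough
in terms of $\eta$, then $\rho\le\eta^2$, and with probability at least $1-1/n$
the first stage returns $k$ frequencies with
$|d_l|\le Cu_l\sqrt{\log n}\le\eta u_l/\rho$. Fix $j$. In particular,
\begin{equation}\label{inv}
|d_l|\le\eta u_l/\rho\quad(l\ne j),\qquad|d_j|\le\eta\Delta_j .
\end{equation}
By Markov's inequality, with probability at least $1-\eps/2$ we also have
\begin{equation}\label{localnoise}
\frac1n\sum_a|\hat w'(\xi_a)|^2\,\omega(\xi_a-f_j)^{-4}\lesssim\sigma^2 .
\end{equation}
We work on the intersection of these two events, which is determined by $y'$.
The bound \eqref{localnoise} carries no logarithm because it concerns only the
noise near $f_j$.

The next lemma, proved in Appendix~\ref{apx:ratio}, compares $q$ with
$q_\phi=\prod_l\sn(\cdot-\phi_l)$.

\begin{lemma}\label{ratio}
Suppose that \eqref{inv} holds with $\eta$ small enough. There is a nonzero real
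multiple $\Theta$ of $q/q_\phi$ with the following properties.
\begin{enumerate}[(i)]
\item $\Theta=g_0-\sum_lg_l\psi_l$ with real coefficients, where
$g_0=1+O(\eta)$, $g_j=(1+O(\eta))d_j$ and $\sum_{l\ne j}|g_l|\lesssim\eta$.
\item $|1/\Theta(z)-1|\lesssim\eta\,\omega(z-\phi_j)^{1/2}$ for $z\in L$.
\item The residue of $\psi_l/\Theta$ at $f_j$ is $1+O(\eta)$ if $l=j$, and is
$O(\eta|d_j|)$ if $l\ne j$.
\end{enumerate}
\end{lemma}

With it we can analyze one solution of the debiasing program.

\begin{lemma}\label{step}
Suppose that \eqref{inv} and \eqref{localnoise} hold with $\eta$ small enough.
Then \eqref{debias} is feasible, and any solution $P$ satisfies
\begin{align}
\sigma\vnorm P&\le(1+C\lambda)\sqrt2\,s_j+C\eta|d_j|,\label{var}\\
\big|\Re\ip x{\chi_j^2P}-d_j\big|&\lesssim\eta|d_j|+(\eta/\lambda)s_j .\label{bias}
\end{align}
\end{lemma}

\begin{proof}
\emph{The noise.} Since $|d_j|\le1/n$, we have
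$\chi_j\lesssim\omega(\cdot-f_j)^{-2}$ on $\R$. So \eqref{quad} and
\eqref{localnoise} give $|\ip{w'}{\chi_jR}|\lesssim\sigma\vnorm R$ for all
$R\in\T_{m-b}$. On $L$ we have $|\psi_j|\lesssim n$ and, for $l\ne j$,
\[
|\psi_l(z)|\lesssim\frac{\omega(\phi_l-\phi_j)\,\omega(z-\phi_j)}{\omega(z-\phi_l)}
\le\omega(z-\phi_j)^2 .
\]
By \eqref{mult}, every $P\in\T_{M+b}$ that vanishes at all the $\phi_l$ therefore
satisfies
\begin{equation}\label{noise}
|\ip{w'}{\chi_j^2P}|+\frac1n|\ip{w'}{\chi_j^2P\psi_j}|
+\max_{l\ne j}|\ip{w'}{\chi_j^2P\psi_l}|\lesssim\sigma\vnorm P .
\end{equation}

\emph{A feasible point.} The function $P_0=p_j\chi_j/\Theta$ lies in $\T_{M+b}$
and vanishes at all the $\phi_l$. Lemma~\ref{ratio}(ii) and \eqref{mult} give
$\vnorm{P_0-p_j\chi_j}\lesssim\eta\vnorm{p_j}$. Hence
$\sigma\vnorm{P_0}\le(1+C\eta)\sqrt2\,s_j$ by \eqref{crb}.

Each $\psi_l/\Theta$ is a real element of $\T_{k/2}$ divided by $q$. By
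\eqref{key} and \eqref{pj}, $\Re\ip x{\chi_j^2P_0\psi_l}$ equals its residue at
$f_j$ multiplied by $\chi(d_j)^3=1+O(\eta)$. Using Lemma~\ref{ratio}(iii),
\eqref{noise} and $ns_j\le\rho\le\eta$, we get
\[
\Re\ip{y'}{\chi_j^2P_0\psi_j}=1+O(\eta),\qquad
\max_{l\ne j}\big|\Re\ip{y'}{\chi_j^2P_0\psi_l}\big|\lesssim s_j+\eta|d_j| .
\]
So a multiple $(1+O(\eta))P_0$ is feasible, and the optimal value $V$ of
\eqref{debias} satisfies
\begin{equation}\label{value}
V\le(1+C\lambda)\sqrt2\,s_j+C\lambda\eta|d_j| .
\end{equation}
This proves \eqref{var}. It also shows that $nV\lesssim\eta$.

\emph{The bias.} Let $P$ be a solution. The polynomial $\chi_j^2P\Theta$ vanishes
at all the $f_l$, so $\ip x{\chi_j^2P\Theta}=0$. Expanding $\Theta$ by
Lemma~\ref{ratio}(i) gives
\[
g_0\Re\ip x{\chi_j^2P}=\sum_lg_l\Re\ip{y'-w'}{\chi_j^2P\psi_l}
=g_j\big(1+O(nV)\big)+O(\eta V/\lambda).
\]
In the last step we used the constraint in \eqref{debias} for $l=j$, the second
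term of its objective for $l\ne j$, and \eqref{noise}. Now \eqref{bias} follows
from \eqref{value} and the estimates for $g_0$ and $g_j$.
\end{proof}

An update replaces $d_j$ by $d_j-\Re\ip x{\chi_j^2P}-\Re\ip{w'}{\chi_j^2P}$. By
Lemma~\ref{step} and \eqref{noise}, the new value has modulus at most
$C\eta|d_j|+Cs_j\le|d_j|/2+Cs_j$. Since $s_j\le\eta^2\Delta_j$, condition
\eqref{inv} is preserved when $\eta$ is small. Initially
$|d_j|\lesssim s_j\sqrt{\log n}$, so after $\lceil\log_2n\rceil$ updates
$|d_j|\lesssim s_j$. For the final solution $P$, Lemma~\ref{step} then gives
\[
\hat f_j-f_j=\Re\ip{w''}{\chi_j^2P}+O\big((\eta/\lambda)s_j\big).
\]
Conditionally on $y'$, the first term is a centered Gaussian. Its standard
deviation is at most
\[
\sqrt{1+\eps^2}\;\sigma\vnorm P/\sqrt2\le(1+\eps/8)(1+C\lambda)s_j .
\]
Choose $\lambda$ so that this is at most $(1+\eps/4)s_j$. Then choose $\eta$ so
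that the remainder is at most $\eps s_j/4$. We conclude that
\[
\PP\big(|\hat f_j-f_j|>ts_j\big)\le
\PP\Big(\big(1+\tfrac\eps4\big)|Z|>t-\tfrac\eps4\Big)+\frac\eps2+\frac1n .
\]
The density $\varphi$ of $|Z|$ satisfies $\varphi(t)\le1$ and $t\varphi(t)\le1$.
So the probability on the right is at most $\PP(|Z|>t)+\eps/2$, which proves
the theorem. \qed

\section{Examples}\label{sec:examples}

By \eqref{crb}, any polynomial in $\T_M$ that satisfies \eqref{pj} gives an upper
bound on $s_j$. We use this in two standard situations.

\begin{corollary}\label{separated}
Let $\gamma>0$, and let $\eps$ be small and $n$ large in terms of $\gamma$.
Suppose that the frequencies are separated by at least $2\pi(2+\gamma)/n$. Then
$s_j\le C\sigma/(|c_j|n^{3/2})$, and Theorems~\ref{resolve} and~\ref{efficient}
apply whenever $\min_l|c_l|\ge C\sigma\sqrt{\log(n)/n}$. Here $C$ depends only on
$\gamma$ and $\eps$.
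\end{corollary}

\begin{proof}
If the frequencies are separated by $2\pi\beta/N$ with $\beta>1$, the least
singular value of their $N\times k$ Vandermonde matrix is at least
$\sqrt{N(1-1/\beta)}$ \cite{aubel}. Take $N=2d+1$ to be the least odd integer
above $n/(2+\gamma/2)$. We obtain $U\in\T_d$ with $U(f_l)=\delta_{jl}$ and
$\vnorm U\le Cn^{-1/2}$, and hence $|U|\le C$ on $\R$. The polynomial
$c_j^{-1}U(\xi)^2\sin(\xi-f_j)\chi(\xi-f_j)$ has degree at most $N+b\le M$ and
satisfies \eqref{pj}. Its norm is at most $C/(|c_j|n^{3/2})$. Finally,
$\Delta_j=1/n$.
\end{proof}

The constant $2$ in the separation is sharp \cite{moitra}. The corollary gives an
amplitude condition free of $k$, and no spurious lines, as Tang, Bhaskar and
Recht \cite{tbr} hoped. It does so for a different program from theirs, and it
assumes that every line is above the threshold.

\begin{corollary}\label{cluster}
Fix $k\ge2$, distinct reals $a_1,\dots,a_k$, and the magnitudes $|c_l|$. Let
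$f_l=\delta a_l$. For almost every choice of phases, all large $n$ and all small
$n\delta$,
\[
s_j\le C\sigma n^{-3/2}(n\delta)^{2-\lceil3k/2\rceil}.
\]
Theorems~\ref{resolve} and~\ref{efficient} then apply whenever
$\sigma\sqrt{\log(n)/n}\le c\,(n\delta)^{\lceil3k/2\rceil-1}$. Here $c$ and $C$ do
not depend on $n$, $\delta$ or $\sigma$.
\end{corollary}

\begin{proof}
Let $h=\lceil k/2\rceil$. Consider the real-linear map that sends a complex
algebraic polynomial $A$ of degree less than $h$ to $(\Re(c_lA(a_l)))_l\in\R^k$.
It is onto when $h$ of the amplitudes are real and the rest are imaginary. Its
minors are analytic in the phases, so it is onto for almost all phases. For
small $\delta$ we can therefore solve
$\Re(c_lA(\delta^{-1}\sin f_l))=\delta_{jl}$ with bounded coefficients.

Let $\tilde\chi$ be the Fej\'er kernel of degree $\lfloor M/(2k)\rfloor$, with
$\tilde\chi(0)=1$. A real multiple of
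\[
A(\delta^{-1}\sin\xi)\,\tilde\chi(\xi)^k\prod_l\sin(\xi-f_l)\in\T_M,
\]
by a factor of order $\delta^{1-k}$, satisfies \eqref{pj}. That multiple is
bounded on $\R$ by $C\delta^{1-k}(n\delta)^{1-h}n^{-k}\omega(\xi)^{-1}$, so its
norm is at most $Cn^{-3/2}(n\delta)^{2-k-h}$. Finally, $\Delta_j\asymp\delta$.
\end{proof}

\begin{remark}
For bounded $k$, the loss from using $M$ in place of $m$ vanishes uniformly over
signals as $\eps\to0$ and $n\to\infty$. To see this, let
$J=\lfloor m/(2k)\rfloor\ge1$ and
\[
R(\xi)=\prod_l\Big(1-\frac1J\sum_{s=1}^Je^{\pm\ii s(\xi-f_l)}\Big)^2 .
\]
Then $R$ has a double zero at each $f_l$, and $\vnorm{R-1}\le4^kJ^{-1/2}$. For
each $|t|\le m$, one choice of sign gives $e^{\ii t\xi}R\in\T_m$. Every tangent
vector $v$ annihilates this polynomial, so $|v_t|\le4^kJ^{-1/2}\vnorm v_m$. Hence
$\vnorm v_M^2\ge(1-C_k(\eps+1/n))\vnorm v_m^2$, with $C_k$ depending only on $k$.
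The claim follows from \eqref{crb}.
\end{remark}

\section{Conclusion and Future Work}

We have shown that the Cram\'er--Rao bound describes both the resolution
threshold and the attainable accuracy for a line spectrum, and that convex
programming reaches both. The reason is that Prony's equations are linear in the
annihilating polynomial, with the tangent map of the model as their matrix.

Several questions remain. We do not know whether the allowance of $\eps n$
samples can be removed when $k$ grows. Condition \eqref{cond} concerns all the
lines at once, and it would be useful to have a version for one resolvable line
among others that are not. We have not treated the amplitudes, which need not
reach their own bound at the same noise level. Finally, we have neither optimized
the constants nor tested the estimator numerically.

\appendix

\section{Proof of Lemma~\ref{local}}\label{apx:local}

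Write $r=r_l$. If $r<20$, the first claim follows from \eqref{crb} and
$0\le\chi\le1$. So let $r\ge20$. On the circle in $\C$ of radius $r/n$ about
$f_l$, the Cauchy--Schwarz inequality gives
$|p_l|\le e^{r/2}\sqrt n\,\vnorm{p_l}$. The polynomial $p_l$ has $r$ zeros within
$1/n$ of $f_l$. Divide by the corresponding linear factors and apply the maximum
principle. For real $\xi$ with $|\xi-f_l|\le r/(10n)$, this gives
\[
|p_l(\xi)|\le\Big(\frac{r/10+1}{r-1}\Big)^re^{r/2}\sqrt n\,\vnorm{p_l}
\le2^{-r}\sqrt n\,\vnorm{p_l}.
\]
For all other real $\xi$ we have $\chi(\xi-f_l)\lesssim r^{-2}$. Since
$\vnorm\chi\lesssim n^{-1/2}$, it follows that
$\vnorm{p_l\,\chi(\cdot-f_l)}\lesssim(2^{-r}+r^{-2})\vnorm{p_l}$. With
\eqref{crb}, this proves the first claim.

For \eqref{arcsum}, suppose first that $z$ is within $1/n$ of $I$. Each term is
at most $2\rho/r_l$, and $r_l$ is at least the number of frequencies in $I$. So
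the sum is at most $2\rho$. Otherwise $|z-f_l|\ge\omega(z-I)/(2n)$ for
$f_l\in I$, and we use
$\sum_{f_l\in I}u_l\le\rho\sum_{f_l\in I}\Delta_l\le2\rho/n$. \qed

\section{Proof of Lemma~\ref{flat}}\label{apx:flat}

Put $\kappa=\rho\sqrt{\log n}$, $\omega_I=\omega(f_j-I)$,
$N_I=\sup_{\theta\in I}N(\theta)$, and
\[
S^2=n\int_0^{2\pi}|\bF(\xi+\ii/n)|^2\,\omega(\xi-f_j)^{-2}\,d\xi .
\]
Then $0<S<\infty$. From $\omega(\xi-f_j)\lesssim\omega(\xi-I)\,\omega_I$ we get
$\sum_I\omega(\xi-I)^{-4}\omega_I^{-2}\lesssim\omega(\xi-f_j)^{-2}$, and
therefore
\begin{equation}\label{NI}
\sum_IN_I^2\,\omega_I^{-2}\lesssim S^2 .
\end{equation}
By \eqref{partial} and \eqref{ctdiff},
\begin{equation}\label{diffF}
\bF(z)-\bF(z_j)=-\sn(z-z_j)\,\bm G(z),\qquad
\bm G(z)=\sum_l\frac{\bm\gamma_l}{\sn(z-f_l)},\qquad
\bm\gamma_l=\frac{\bF_l}{\sn(z_j-f_l)} .
\end{equation}
Lemma~\ref{residue} and \eqref{arcsum} at the point $z_j$ give
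$\Gamma_I:=\sum_{f_l\in I}|\bm\gamma_l|\lesssim\kappa N_I/\omega_I$.

For $\Im u>0$ we have $1/\sn u=-\ii\sum_{t\ge0}e^{\ii(t+1/2)u}$. We apply
Parseval's identity on $L$ and enlarge the sum to all integers $t$. The Poisson
kernel $\sum_{t\in\Z}e^{-2|t|/n}e^{\ii tu}$ is $O(n\,\omega(u)^{-2})$, so
\begin{align*}
\vnorm{\bm G(\cdot+\ii/n)}^2
&\le\sum_{t\in\Z}e^{-2|t|/n}\Big|\sum_l\bm\gamma_le^{-\ii(t+1/2)f_l}\Big|^2\\
&\lesssim n\sum_{l,l'}\frac{|\bm\gamma_l|\,|\bm\gamma_{l'}|}{\omega(f_l-f_{l'})^2}
\lesssim n\sum_I\Gamma_I^2\lesssim n\kappa^2S^2 .
\end{align*}
The last two steps use Young's inequality over the arcs, and \eqref{NI}. For
$z=\xi+\ii/n$ we have $|\sn(z-z_j)|\le\omega(\xi-f_j)/n$. Hence
\[
n\int_0^{2\pi}|\bF(\xi+\ii/n)-\bF(z_j)|^2\,\omega(\xi-f_j)^{-2}\,d\xi\lesssim\kappa^2S^2 .
\]
The triangle inequality now gives $S\le C|\bF(z_j)|+C\kappa S$. For small
$\kappa$ we conclude that $S\lesssim|\bF(z_j)|$. In particular $\bF(z_j)\ne0$.

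Finally, let $0<|z-f_j|\le\Delta_j/2$. Then $|\sn(z-z_j)|\lesssim1/n$, and
$|z-f_l|\ge\Delta_l/2$ for $l\ne j$. By \eqref{diffF}, Lemma~\ref{residue} and
\eqref{arcsum},
\[
|\bF(z)-\bF(z_j)|\lesssim\sum_l\frac{|\bF_l|}{\omega(f_l-f_j)\,|z-f_l|}
\lesssim\frac{u_j\sqrt{\log n}}{|z-f_j|}\,N(f_j)+\kappa\sum_I\frac{N_I}{\omega_I^2}.
\]
Here $N(f_j)\le S$, and the last sum is $O(S)$ by \eqref{NI} and the
Cauchy--Schwarz inequality. \qed

\section{Proof of Lemma~\ref{ratio}}\label{apx:ratio}

Choose real representatives of the frequencies for which the $d_l$ are small.
By \eqref{inv}, $|d_l|\le\eta\Delta_l$ for all $l$. So $|z-\phi_l|\asymp|z-f_l|$
whenever $|z-f_l|\ge\Delta_l/2$. This condition holds for $z\in L$, and for
$z=f_{l'}$ or $z=\phi_{l'}$ with $l'\ne l$. We also note that
\begin{equation}\label{dj}
|d_j|\,\omega(f_l-f_j)\le2\eta\,|f_l-f_j|\qquad(l\ne j).
\end{equation}

For $l\ne j$, put
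\[
e_l(z)=\frac{\sn(d_l)\,\sn(z-\phi_j)}{\sn(z-\phi_l)\,\sn(\phi_j-f_l)} .
\]
The addition formula gives
$\sn(z-f_l)/\sn(z-\phi_l)=\cos(d_l/2)-\sn(d_l)\ct(z-\phi_l)$. By \eqref{ctdiff},
this ratio divided by its value at $z=\phi_j$ is $1+e_l(z)$. Thus, with
$\Lambda=\prod_{l\ne j}(1+e_l)$, the function
\begin{equation}\label{theta}
\Theta(z)=\Lambda(z)\frac{\sn(z-f_j)}{\sn(z-\phi_j)}
=\Lambda(z)\big(\cos(d_j/2)-\sn(d_j)\ct(z-\phi_j)\big)
\end{equation}
is a nonzero real multiple of $q/q_\phi$.

We first estimate the product. Let $|\Im z|\le1/n$ and $R=|z-\phi_j|$, and
consider those $l\ne j$ with $|z-f_l|\ge\Delta_l/2$. For them,
\[
|e_l(z)|\lesssim\frac{|d_l|\,R}{|z-f_l|\,|\phi_j-f_l|}
\le\frac{|d_l|}{|z-f_l|}+\frac{|d_l|}{|\phi_j-f_l|}\lesssim\eta .
\]
The frequencies within $2R+1/n$ of $\phi_j$ lie in $O(1+nR)$ arcs. By
\eqref{inv} and \eqref{arcsum}, they contribute $O(\eta\log(2+nR))$ to
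$\sum_l|e_l(z)|$. For the other frequencies $|z-f_l|\ge|\phi_j-f_l|/2$. By the
first bound above and \eqref{arcsum}, they contribute at most a constant times
$\eta\,nR\sum_{s\ge1+nR}s^{-2}\lesssim\eta$. So the logarithm of the product over
these $l$ is $O(\eta\log(2+nR))$, and for small $\eta$,
\begin{equation}\label{prod}
\Big|\prod_l(1+e_l(z))^{\pm1}-1\Big|\lesssim\eta\,\omega(z-\phi_j)^{1/2}.
\end{equation}

On $L$, the estimate \eqref{prod} covers all of $\Lambda$, and the second factor
in \eqref{theta} is $1+O(\eta)$. This proves (ii).

At $z=f_j$, \eqref{prod} gives $\Lambda(f_j)=1+O(\eta)$. The residue of
$\psi_l/\Theta$ at $f_j$ equals
\[
\frac{\cos(d_j/2)}{\Lambda(f_j)}\quad\text{if }l=j,\qquad
\frac{\omega(\phi_l-\phi_j)\,\sn(d_j)^2}{\Lambda(f_j)\,\sn(f_j-\phi_l)}\quad\text{if }l\ne j .
\]
Together with \eqref{dj}, this proves (iii).

The functions $\Theta$ and $\psi_l$ are real, periodic and bounded at
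$\pm\ii\infty$. Modulo $2\pi$, the only pole of $\psi_l$ is a simple one at
$\phi_l$, and $\Theta$ has at most simple poles at these points. So the expansion
in (i) exists by Liouville's theorem. For $l\ne j$ we compare residues at
$\phi_l$, and bound the factors of $\Lambda$ other than the $l$th by
\eqref{prod}. This gives
\[
|g_l|\lesssim\frac{|d_l|}{|\phi_j-f_l|\;\omega(\phi_j-f_l)^{1/2}} .
\]
By \eqref{inv} and \eqref{arcsum},
$\sum_{l\ne j}|g_l|\lesssim\eta\sum_I\omega(\phi_j-I)^{-3/2}\lesssim\eta$.

Finally we compare Laurent expansions at $\phi_j$, where $\Lambda=1$ and
$\psi_l=0$ for $l\ne j$. This gives $g_j=\sn d_j=(1+O(\eta))d_j$ and
$g_0=\cos(d_j/2)-\sn(d_j)\Lambda'(\phi_j)$. By \eqref{dj}, \eqref{inv} and
\eqref{arcsum},
\[
|d_j\Lambda'(\phi_j)|\lesssim\sum_{l\ne j}\frac{|d_j|\,|d_l|}{|f_j-f_l|^2}
\lesssim\eta^2\sum_I\omega(f_j-I)^{-2}\lesssim\eta^2 .
\]
Hence $g_0=1+O(\eta)$, which completes the proof of (i). \qed

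\end{document}
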